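\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,parskip,mathtools,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\itr}{\operatorname{int}}
\newcommand{\cgh}[1]{c^{\mathrm{GH}}_{#1}}

\title{On the Lagrangian capacity of general toric domains and of convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the Lagrangian capacity of an arbitrary toric domain in terms of the Chv\'atal--Gomory closure of its moment image. In every dimension, this computes the capacity on a class of domains which contains the convex and concave toric domains, and on which the answer depends on lattice points and need not be the diagonal. The only holomorphic input is the theorem of Cieliebak--Mohnke for the ball. We then disprove two natural extensions. First, toric fibres do not always compute the Lagrangian capacity of a toric domain. Second, there are smooth strictly convex domains in $\R^4$, arbitrarily close to the ball, whose Lagrangian capacity is smaller than $\lim_k c_k^{\mathrm{EH}}/k$. This answers a question of Cieliebak--Mohnke in the negative and disproves a conjecture of Gutt--Pereira--Ramos.
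\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

For a Lagrangian torus $L$ in a symplectic manifold $X$, let $A_{\min}(L)$ be the infimum of the positive areas of classes in $\pi_2(X,L)$. The \textbf{Lagrangian capacity} $c_L(X)$ of Cieliebak--Mohnke \cite{CM18} is the supremum of $A_{\min}(L)$ over all embedded Lagrangian tori $L\subset X$.

Let $\mu(z)=\pi(|z_1|^2,\ldots,|z_n|^2)$. In this paper a \textbf{toric domain} is a set $X_\Omega=\mu^{-1}(\Omega)\subset\C^n$, where $\Omega$ is a compact neighbourhood of $0$ in $\R^n_{\geq0}$ which is star-shaped about $0$. Three numbers $\delta_\Omega\leq\tau_\Omega\leq\eta_\Omega$ are attached to it:
\begin{align*}
\delta_\Omega&\coloneqq\sup\{a\mid(a,\ldots,a)\in\Omega\},\\
\tau_\Omega&\coloneqq\sup\{a\mid\Omega\cap a\Z^n_{\geq1}\neq\varnothing\},\\
\eta_\Omega&\coloneqq\max\{\min(x_1,\ldots,x_n)\mid x\in\Omega\}.
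\end{align*}
The first is the \textbf{diagonal}. The second is the supremum of $A_{\min}$ over the Lagrangian fibres of $\mu$ in $X_\Omega$, so $\tau_\Omega\leq c_L(X_\Omega)$. All three agree if $\Omega$ is \textbf{downward closed}, meaning that $x\in\Omega$ and $0\leq y_i\leq x_i$ for all $i$ imply $y\in\Omega$. Convex and concave toric domains in the sense of \cite{GH18,Per22} have this property, and so do monotone toric domains.

Cieliebak--Mohnke computed $c_L$ for the ball and the cylinder. Pereira \cite{Per22} proved that $c_L(X_\Omega)=\delta_\Omega$ for $4$-dimensional convex toric domains, and for all convex or concave toric domains assuming a virtual perturbation scheme for linearized contact homology. His proof goes through the inequality
\begin{equation}\label{eq:gh}
c_L(X)\leq\inf_k\frac{\cgh{k}(X)}{k},
\end{equation}
where $\cgh{k}$ are the Gutt--Hutchings capacities \cite{GH18}. Faisal--Li \cite{FL26} have since proved \eqref{eq:gh} and the formula $c_L=\delta_\Omega$ without that assumption, and for aspherical spin Lagrangians, using chain level string topology.

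For a general toric domain, \eqref{eq:gh} gives $c_L(X_\Omega)\leq\eta_\Omega$. As Gutt--Pereira--Ramos \cite{GPR22} observed, this determines $c_L(X_\Omega)$ when $\Omega$ happens to meet $\eta_\Omega\Z^n_{\geq1}$. There are then two natural directions in which to extend the formula for convex or concave toric domains.

\begin{question}\label{q:toric}
What is $c_L(X_\Omega)$ when $\tau_\Omega<\eta_\Omega$? Is it always $\eta_\Omega$, or always $\tau_\Omega$?
\end{question}

\begin{question}[{\cite{CM18}, see also \cite[Section 1]{GH18}}]\label{q:convex}
Is $c_L(X)=\lim_k c_k^{\mathrm{EH}}(X)/k$ for every convex domain $X\subset\C^n$?
\end{question}

Here $c_k^{\mathrm{EH}}$ are the Ekeland--Hofer capacities, which equal $\cgh{k}$ on star-shaped domains \cite{GR24}.

\subsection{Main results}

Let $h_\Omega(m)\coloneqq\max_{x\in\Omega}m\cdot x$. For $a>0$, define
\[
\Omega^{(a)}\coloneqq\bigl\{x\in\Omega\bigm| x_i\geq a\text{ for all }i,\ \ m\cdot x\leq a\lfloor h_\Omega(m)/a\rfloor\text{ for all }m\in\Z^n\bigr\}
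\]
and $\kappa_\Omega\coloneqq\sup\{a\mid\Omega^{(a)}\neq\varnothing\}$. The rounded inequalities are those which define the Chv\'atal--Gomory closure in integer programming \cite{Chv73}.

\begin{theorem}\label{thm:bound}
Let $X_\Omega\subset\C^n$ be any toric domain. Every Lagrangian torus $L\subset X_\Omega$ with $A_{\min}(L)=a>0$ intersects $\mu^{-1}(\Omega^{(a)})$. In particular,
\[
\tau_\Omega\leq c_L(X_\Omega)\leq\kappa_\Omega\leq\eta_\Omega.
\]
\end{theorem}

This gives the following extension of the formula of Pereira and Faisal--Li.

\begin{theorem}\label{thm:formula}
We have $c_L(X_\Omega)=\tau_\Omega$ for every toric domain of one of the following two kinds.
\begin{enumerate}
\item $\Omega$ is the intersection of a downward closed set with any family of half-spaces $\{m\cdot x\leq b\}$, where $b>0$ and $m\in\Z^n$ has either no negative entry or a single one, equal to $-1$.
\item $\Omega=\{x\in\R^n_{\geq0}\mid Ax\leq b\}$, where $A$ is a totally unimodular matrix.
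\end{enumerate}
\end{theorem}

The empty family of half-spaces gives back the convex and concave cases. For a new case, fix an integer $N\geq2$ and $0<b\leq N-1$, and let $\Omega=\{x\in\R^2_{\geq0}\mid x_2\leq1,\ Nx_1-x_2\leq b\}$. Then, reading $b/0$ as $+\infty$,
\[
\delta_\Omega=\frac{b}{N-1},\qquad c_L(X_\Omega)=\max_{1\leq j\leq N}\min\Bigl(\frac1j,\frac{b}{N-j}\Bigr),\qquad\eta_\Omega=\frac{1+b}{N}.
\]
So $c_L$ is a staircase as a function of $b$, and it equals $\eta_\Omega$ for only finitely many $b$. For $N=2$ and $b=1/4$ the three numbers are $1/4$, $1/2$ and $5/8$. In Corollary \ref{cor:plane} we determine all convex $\Omega\subset\R^2$ for which $c_L(X_\Omega)=\eta_\Omega$.

It is tempting to expect that $c_L=\tau_\Omega$ with no hypothesis. This already fails for a convex polygon.

\begin{theorem}\label{thm:fibres}
If $\Omega=\{x\in\R^2_{\geq0}\mid-1\leq3x_2-4x_1\leq2,\ x_1\leq3/2\}$, then $c_L(X_\Omega)>1=\tau_\Omega$.
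\end{theorem}

Our last result settles Question \ref{q:convex}. Let $B^{2n}(b)\coloneqq\{z\in\C^n\mid\pi|z|^2\leq b\}$.

\begin{theorem}\label{thm:convex}
There are smooth strictly convex domains $X\subset\C^2$, invariant under the Hopf action and arbitrarily $C^\infty$-close to $B^4(2)$, such that
\[
c_L(X)<1=\inf_k\frac{\cgh{k}(X)}{k}=\lim_k\frac{\cgh{k}(X)}{k}.
\]
\end{theorem}

Both $c_L$ and $\liminf_k\cgh{k}/k$ are cube normalized in the sense of \cite{GPR22}. Hence the conjecture made there, that all cube normalized capacities agree on convex domains, is false.

We do not obtain a formula for $c_L$ of every toric domain, and we do not address Question \ref{q:convex} in dimensions above $4$.

\subsection{Outline}

\textbf{Section \ref{sec:2}} states the results that we quote. No proof in this paper uses \eqref{eq:gh} or a virtual perturbation scheme.

\textbf{Section \ref{sec:3}} treats toric domains. We lift a torus to higher dimensions by reversing symplectic reduction, as in \cite{AM13}. The closest earlier result is due to Faisal \cite[Theorem 5]{Fai26}. He combines such a lift with \cite{FL26} to show that a Lagrangian torus in a closed toric manifold has a point where every facet function is at least $A_{\min}$. We add two things: the rounding of all supporting half-spaces, and an elementary reduction of the bound $c_L\leq\eta_\Omega$ to the case of the ball. The construction for Theorem \ref{thm:fibres} was suggested by the integral tori of Hind--Kerman \cite{HK24} and Hicks--Mak \cite{HM22}, which avoid the integral fibres.

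\textbf{Section \ref{sec:4}} proves Theorem \ref{thm:convex}. We dent the ball over three disjoint discs in $\C P^1$, each with $30\%$ of the area. No circle bisecting $\C P^1$ avoids all three, and we turn this into an obstruction for arbitrary tori with nearly maximal $A_{\min}$. Stretching the neck along $L$ for curves with constraints on $L$ is the method of \cite{CM18,DGI16,HO20,HK24}. We apply it to embedded curves of very high genus.

\section{Preliminaries}\label{sec:2}

\subsection{Capacities}

Let $\lambda=\sum_i\mu_i\,\dd\theta_i$ be the standard Liouville form of $\C^n$, where $\theta_i\in\R/\Z$ are the angles. For $a>0$, an \textbf{$a$-torus} is an embedded Lagrangian torus in $\C^n$ on which the periods of $\lambda$ form the group $a\Z$. A star-shaped domain $X$ is contractible, and by Gromov's theorem it contains no exact Lagrangian torus. So $c_L(X)$ is the supremum of those $a$ for which $X$ contains an $a$-torus.

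\begin{theorem}[{\cite[Corollary 1.3]{CM18}}]\label{thm:ball}
If $B^{2N}(b)$ contains an $a$-torus, then $Na\leq b$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.1 and 1.6]{GH18}}]\label{thm:gh}
On star-shaped domains in $\C^2$ the capacities $\cgh{k}$ are monotone and conformal, and $\cgh{k}(B^4(2))=2\lceil k/2\rceil$. If $\partial X$ is nondegenerate, then $\cgh{k}(X)$ is the action of a Reeb orbit of Conley--Zehnder index $2k+1$.
\end{theorem}

\subsection{Holomorphic curves}\label{sec:curves}

Let $(M,\omega)$ be a symplectic blow-up of $\C P^2$. For $A\in H_2(M)$, put
\[
N(A)\coloneqq\tfrac12(A^2+c_1(A)).
\]
The next theorem combines the wall crossing formula, Taubes' theorem and Gromov compactness.

\begin{theorem}[\cite{LL95,LL99,Tau96}]\label{thm:taubes}
Suppose that $c_1(M)\cdot[\omega]>0$, and let $D\in H_2(M)$ satisfy $D^2>0$, $\omega(D)>0$ and $N(D)\geq0$. For every compatible $J$ and every set of $N(D)$ points, $D$ is represented by a positive integer combination of irreducible $J$-holomorphic curves whose union contains the points.
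\end{theorem}

We also use positivity of intersections and the adjunction inequality \cite{MS12}. The latter says that a simple curve of class $A$ with connected domain of genus $g$ satisfies $g-1+c_1(A)\leq N(A)$, with equality exactly when the curve is embedded.

Let $L\subset M$ be a Lagrangian torus. Fix a flat metric on $L$ and a Weinstein neighbourhood $\{|p|\leq r\}\subset T^*L=T^2\times\R^2$. The Reeb orbits of $S^*L$ are the oriented closed geodesics. They come in Morse--Bott circles, and their action is their length. Fix a $T^2$-invariant cylindrical almost complex structure on $\R\times S^*L$. Let $J^+$ on $M\setminus L$ and $J^-$ on $T^*L$ be compatible structures which agree with it on $\{0<|p|\leq r\}$ and near infinity, respectively. They define a neck stretching family $J_t$ on $M$.

By SFT compactness \cite{BEHWZ03,CM05}, a sequence of $J_t$-holomorphic curves of fixed class and genus with $t\to\infty$ has a subsequence converging to a building of the same arithmetic genus. The building has a \textbf{top level} in $M\setminus L$, \textbf{middle levels} in $\R\times S^*L$ and a \textbf{bottom level} in $T^*L$. Every nonconstant middle or bottom component has a positive puncture, by exactness. It has at least two punctures, since closed geodesics are nonzero in $H_1(L)$.

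\begin{lemma}\label{lem:generic}
Fix a finite set of points of $L$. For generic $J^-$ the following holds.
\begin{enumerate}
\item A simple irreducible curve in $T^*L$ of genus $g$ with $s$ punctures contains at most $g+s-1$ of the points. We call it \textbf{rigid} if equality holds.
\item No two different punctures of rigid curves, whether on the same curve or not, are asymptotic to covers of the same Reeb orbit.
\end{enumerate}
\end{lemma}
\begin{proof}
When the orbits move freely in their families, the index is $(2g-2+s)+s$, because each geodesic has Morse index $0$ and nullity $1$ (see \cite{Bou02}, and \cite[Section 3]{DGI16} for $g=0$). A point constraint lowers the index by $2$, and a coincidence of two orbits lowers it by $1$. A curve through one of the points enters the region where $J^-$ may be perturbed. The usual transversality theorem for simple, possibly disconnected curves with Morse--Bott asymptotic constraints \cite{Bou02,Wen10} therefore applies. For generic $J^-$, the countably many moduli spaces of negative index are empty.
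\end{proof}

\section{Computations for toric domains}\label{sec:3}

\subsection{Lifting Lagrangian tori}

\begin{lemma}\label{lem:lift}
Let $L\subset\C^n$ be an $a$-torus. For $j=1,\ldots,r$, let $f_j(x)=m_j\cdot x+b_j$ be positive on $\mu(L)$, where $m_j\in\Z^n$ and $b_j\in a\Z$. Then $\C^{n+r}$ contains an $a$-torus with moment image $\{(x,f_1(x),\ldots,f_r(x))\mid x\in\mu(L)\}$.
\end{lemma}
\begin{proof}
Denote the action of $\theta\in\R^n/\Z^n$ on $\C^n$ by $R_\theta$. Map $L\times\R^r/\Z^r$ to $\C^n\times\C^r$ by
\[
(z,\varphi)\longmapsto\Bigl(R_{-\sum_j\varphi_jm_j}z,\ \bigl(\sqrt{f_j(\mu(z))/\pi}\;e^{2\pi i\varphi_j}\bigr)_j\Bigr).
\]
This is an embedding, because the last $r$ coordinates determine $\varphi$. It pulls $\lambda$ back to
\[
\lambda|_L-\sum_j(m_j\cdot\mu)\,\dd\varphi_j+\sum_jf_j(\mu)\,\dd\varphi_j=\lambda|_L+\sum_jb_j\,\dd\varphi_j,
\]
which is closed and has period group $a\Z$.
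\end{proof}

\begin{lemma}\label{lem:repeat}
Let $L\subset\C^n$ be an $a$-torus, $v\in\Z^n_{\geq1}$ and $\varepsilon>0$. There is an $a$-torus $L'\subset\C^{v_1}\times\cdots\times\C^{v_n}$ with the following property. For each $(Z_{ij})\in L'$, the numbers $x_i'=\pi|Z_{ij}|^2$ do not depend on $j$, and some $x\in\mu(L)$ satisfies $x_i'\leq x_i+\varepsilon$ for all $i$.
\end{lemma}
\begin{proof}
Every disc $B^2(R)$ has an area preserving embedding $\sigma$ into $\C\setminus\{0\}$ with $\pi|\sigma(z)|^2\leq\pi|z|^2+\varepsilon$. It takes the concentric circles to nested, nearly rectangular loops in the coordinates $(\mu,\theta)\in(0,\infty)\times(0,1)$; see \cite{Tra95} or \cite[Section 3.1]{Sch05}. After applying $\sigma$ in each factor, we have an $a$-torus on which all the $\mu_i$ are positive. Now apply Lemma \ref{lem:lift}, using each coordinate function $x_i$ exactly $v_i-1$ times.
\end{proof}

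\begin{lemma}\label{lem:stable}
If $B^{2k}(b)\times\C^r$ contains an $a$-torus, then $ka\leq b$.
\end{lemma}
\begin{proof}
Use Lemma \ref{lem:repeat} to repeat each of the first $k$ coordinates $K$ times. Theorem \ref{thm:ball} gives $(Kk+r)a\leq K(b+k\varepsilon)+C$, with $C$ independent of $K$. Let $K\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{The nondisjoint union of cylinders}

The next proposition also follows from \cite{FL26}. We deduce it from Lemma \ref{lem:stable} by a construction in the spirit of symplectic folding, which moves a small coordinate into the first position.

\begin{proposition}\label{prp:union}
If $L\subset\C^n$ is an $a$-torus, then some $x\in\mu(L)$ has $x_i\geq a$ for all $i$.
\end{proposition}
\begin{proof}
Let $\eta=\max_{x\in\mu(L)}\min_ix_i$, and fix $k\geq1$ and $\varepsilon>0$. Lemma \ref{lem:repeat} with $v=(k,\ldots,k)$ gives an $a$-torus $L'$ in the space $\C^{n\times k}$ of matrices, on which $\min_ix_i'\leq\eta+\varepsilon$. Let $T\subset(\R^{2n},\sum_i\dd p_i\wedge\dd q_i)$ be a product of $n$ loops, each enclosing area $a$, on which $|p_i|\leq\varepsilon$. We apply two symplectomorphisms of $\C^{n\times k}\times\R^{2n}$ to the $a$-torus $L'\times T$.

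The first one rotates each $Z_{i1}$ by the angle $-2\pi q_i$ and adds $\pi|Z_{i1}|^2$ to $p_i$. It preserves $\lambda+\sum_ip_i\,\dd q_i$. On the new torus we have $|p_i-x_i'|\leq\varepsilon$.

For the second one, put $\rho=\varepsilon/nk$, and for $j=1,\ldots,k$ define
\[
I_j(p)\coloneqq\bigl\{i\bigm|p_i+ij\rho<\min\nolimits_l(p_l+lj\rho)+\rho/2\bigr\}\subset\{1,\ldots,n\}.
\]
If $i\in I_j(p)$ then $p_i\leq\min_lp_l+\varepsilon$, so on our torus $x_i'\leq\eta+4\varepsilon$. If $i\neq l$ both lie in $I_j(p)$, then $|p_i-p_l+(i-l)j\rho|<\rho/2$. For given $p,i,l$ this holds for at most one $j$. Hence $\sum_j|I_j(p)|\leq k+\binom n2$.

A partition of unity gives smooth unit vectors $u_j(p)\in\R^n$ supported in $I_j(p)$. Since $\R^n$ is contractible, there are smooth maps $U_j\colon\R^n\to O(n)$ with first row $u_j$. Let $U(p)$ be the unitary map of $\C^{n\times k}$ which multiplies the $j$th column by $U_j(p)$. The pullback of $\lambda$ under $(Z,p)\mapsto U(p)Z$ has the form $\lambda+\sum_iG_i(Z,p)\,\dd p_i$. So the diffeomorphism
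\[
(Z,q,p)\longmapsto(U(p)Z,\ q+G(Z,p),\ p)
\]
preserves $\lambda-\sum_iq_i\,\dd p_i$. By the Cauchy--Schwarz inequality, on our torus
\[
\sum_j\pi|(U(p)Z)_{1j}|^2\leq\sum_j\sum_{i\in I_j(p)}x_i'\leq\Bigl(k+\tbinom n2\Bigr)(\eta+4\varepsilon).
\]
By Lemma \ref{lem:stable}, applied to the first row, the right-hand side is at least $ka$. Letting $k\to\infty$ and $\varepsilon\to0$ gives $a\leq\eta$.
\end{proof}

\subsection{Computations with rounding}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
For $m\in\Z^n$, the function
\[
f_m(x)\coloneqq a\lfloor h_\Omega(m)/a\rfloor+a-m\cdot x
\]
is positive on $\Omega$. Given finitely many $m$, lift $L$ using these functions in Lemma \ref{lem:lift}, and apply Proposition \ref{prp:union} to the lift. We obtain $x\in\mu(L)$ with $x_i\geq a$ for all $i$ and $f_m(x)\geq a$ for the chosen $m$. As $\mu(L)$ is compact, a single $x$ works for every $m$. This point lies in $\Omega^{(a)}$.
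\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
By Theorem \ref{thm:bound}, it suffices to show that $\Omega$ meets $a\Z^n_{\geq1}$ whenever $\Omega^{(a)}$ contains a point $x$. We rescale so that $a=1$.

In the first case let $y_i=\lfloor x_i\rfloor\geq1$. Then $y$ lies in the downward closed set. For each of the half-spaces,
\begin{align*}
m\cdot y&<m\cdot x+1&&[\text{by the hypothesis on }m]\\
&\leq\lfloor b\rfloor+1&&[\text{since }x\in\Omega^{(1)}].
\end{align*}
Since $m\cdot y$ is an integer, $m\cdot y\leq b$. Thus $y\in\Omega$.

In the second case, the polytope $\{y\mid y_i\geq1,\ Ay\leq\lfloor b\rfloor\}\subset\Omega$ contains $x$, so it has a vertex. This vertex is integral by Cramer's rule and total unimodularity.
\end{proof}

\begin{corollary}\label{cor:plane}
If $\Omega\subset\R^2_{\geq0}$ is convex, then $c_L(X_\Omega)=\eta_\Omega$ if and only if $\Omega$ meets $\eta_\Omega\Z^2_{\geq1}$.
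\end{corollary}
\begin{proof}
Rescale so that $\eta_\Omega=1$. If $\Omega$ meets $\Z^2_{\geq1}$, then $\tau_\Omega=1$ and Theorem \ref{thm:bound} applies. Suppose that it does not, and that $c_L(X_\Omega)=1$. Then $\kappa_\Omega=1$. By compactness and upper semicontinuity of the floor function, $\Omega^{(1)}$ contains a point. Up to symmetry it is $(1,y)$, with $j<y<j+1$ for an integer $j\geq1$.

By convexity, $x_1\leq1$ on $\Omega$, and $x_2<j+1$ on $\Omega\cap\{x_1=1\}$. So $h_\Omega(K,1)<K+j+1$ for large $K\in\Z$. The rounded inequality for $m=(K,1)$ gives $y\leq j$, a contradiction.
\end{proof}

\subsection{A torus which does better than the fibres}

\begin{proof}[Proof of Theorem \ref{thm:fibres}]
The point $(1,1)$ lies in $\Omega$. If $a>1$ and $a(i,j)\in\Omega$ with $i,j\in\Z_{\geq1}$, then $i=1$ and $-1<3j-4<2$, which is impossible. So $\tau_\Omega=1$. It remains to find a $1$-torus in $\itr X_\Omega$, since such a torus can be enlarged slightly.

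Put $y=\mu_1-1$, $\theta=\theta_1$ and $x=\mu_2-1$, and pass to the cover on which $q=\theta_2$ is real valued. Near $y=0$, the domain is given by $0\leq w\leq1$, where $w=x-\frac43y$. Let $K=\{0\leq x,q\leq1,\ y=0\}$, the product of a square and a circle.

Since $e^{2\pi ij\cdot4/3}\neq1$ for $j=1,2$, there is a smooth function $\psi(x,\theta)$, periodic in $\theta$, with
\[
\psi(x,\theta+\tfrac43)-\psi(x,\theta)=\cos2\pi\theta+\tfrac15x\cos4\pi\theta.
\]
Let $F=\frac1{20}(1-2x)q+\psi(x,\theta+\frac43q)$, and let $\phi^t$ be the Hamiltonian flow
\[
\dot x=\partial_qF,\qquad\dot q=-\partial_xF,\qquad\dot y=\partial_\theta F,\qquad\dot\theta=0.
\]
We have $\dot w=\frac1{20}(1-2x)$, and $w=x$ on $K$. So $0<w<1$ on $\phi^t(K)$ for small $t>0$.

We claim that for small $t>0$ the set $\phi^t(K)$ is disjoint from its translate by $1$ in the $q$ direction. Consider
\[
\Delta(x,\theta)\coloneqq F|_{q=1}-F|_{q=0}=\tfrac1{20}(1-2x)+\cos2\pi\theta+\tfrac15x\cos4\pi\theta.
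\]
If the claim fails, there are $t\to0^+$ and points $(x,q,\theta)$, $(x',q',\theta)$ of $K$ whose images under $\phi^t$ differ by that translation. Along a subsequence, $q\to1$, $q'\to0$, and both $(x,\theta)$ and $(x',\theta)$ tend to some $(x_0,\theta_0)$. Comparing the $y$ coordinates gives $\partial_\theta\Delta(x_0,\theta_0)=0$. Comparing the $q$ coordinates gives
\[
t\,\partial_x\Delta(x_0,\theta_0)+o(t)=q-q'-1\leq0.
\]
But $\partial_\theta\Delta=-2\pi\sin(2\pi\theta)(1+\frac45x\cos2\pi\theta)$ vanishes only for $\theta\in\{0,\frac12\}$, and there $\partial_x\Delta=\frac1{10}$. This proves the claim.

Hence a neighbourhood of $\phi^t(K)$ projects injectively into $\itr X_\Omega$. Let $C$ be a smooth embedded loop in the $(x,q)$-plane, close to the boundary of the square and enclosing area $1$. The projection of $\phi^t(C\times\{y=0\})$ is the required $1$-torus.
\end{proof}

\section{Computations for a convex domain}\label{sec:4}

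\subsection{The domain and its Gutt--Hutchings capacities}

The function $\zeta=\mu_2/(\mu_1+\mu_2)$ descends to $\C P^1$, where the disc $\{\zeta\leq0.3\}$ has $30\%$ of the area. Choose three Hamiltonian diffeomorphisms of $\C P^1$ which take this disc to three disjoint discs. They lift to symplectomorphisms $\Psi_1,\Psi_2,\Psi_3$ of $\C^2\setminus\{0\}$ which preserve $|z|$ and commute with multiplication by $\C^*$.

Let $f\colon[0,1]\to\R_{\geq0}$ be smooth, convex, and positive exactly on $[0,0.3)$. The function
\[
g(x)\coloneqq(x_1+x_2)\Bigl(1+f\Bigl(\frac{x_2}{x_1+x_2}\Bigr)\Bigr)
\]
is convex and homogeneous of degree $1$. Define $G=g\circ\mu\circ\Psi_i^{-1}$ on the cone $\Psi_i(\{\zeta\leq0.3\})$, and $G=\pi|z|^2$ outside the three cones. Our domain is
\[
X\coloneqq\{G\leq2\}\subset B^4(2).
\]
It is smooth and Hopf invariant. After multiplying $f$ by a small positive constant, $X$ is as $C^\infty$-close to $B^4(2)$ as we wish, and in particular strictly convex.

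\begin{lemma}\label{lem:cgh}
For every $k$ we have $k\leq\cgh{k}(X)\leq2\lceil k/2\rceil$.
\end{lemma}
\begin{proof}
The upper bound holds by monotonicity. The Reeb flow on $\{g\circ\mu=2\}$ rotates $\theta_i$ with speed $\partial_ig/2$, and its linearization is this rotation composed with a shear. So an orbit of action $T$ has mean index $T(\partial_1g+\partial_2g)$. By convexity and homogeneity, $\partial_1g+\partial_2g\leq g(1,1)=2$. Near any of its orbits, the Reeb flow of $\partial X$ is conjugate to this flow by some $\Psi_i$, or agrees with that of $\partial B^4(2)$. Thus every orbit of $\partial X$ has mean index at most twice its action.

Apply Theorem \ref{thm:gh} to nondegenerate domains converging smoothly to $X$. The orbits which represent $\cgh{k}$ have mean index at least $2k$. A subsequence converges to an orbit of $\partial X$ with action $\cgh{k}(X)$ and mean index at least $2k$. The lower bound follows.
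\end{proof}

\subsection{A rational surface}

Collapse the Hopf circles of $\partial B^4(2)$ to obtain $\C P^2$. The maps $\Psi_i$ induce symplectomorphisms of $\C P^2\setminus\{0\}$. Put $\xi=2-\mu_1-\mu_2$ and
\[
Q\coloneqq\{\mu_2\leq0.56,\ \xi\leq1/\ell\}.
\]
Here $\ell\geq15$ is an integer so large that $(2-1/\ell)(1+f(0.29))>2$. On $Q$ we have $\zeta\leq0.29$ and $g\circ\mu>2$. Hence the sets $\Psi_i(Q)$ are disjoint from each other and from $X$.

We will prove that $c_L(X)\leq1-1/80\ell$. Assume otherwise. Then $\itr X$ contains an $a$-torus $L$ such that
\[
\varepsilon\coloneqq2-2a\quad\text{satisfies}\quad0\leq\varepsilon<1/40\ell,
\]
where $\varepsilon\geq0$ by Theorem \ref{thm:ball}. We fix $L$ for the rest of the paper. The homomorphism $\phi\coloneqq[\lambda|_L]/a\colon H_1(L)\to\Z$ is surjective.

Choose $e_1>\cdots>e_\ell$ in $(1/2\ell,1/\ell)$ with sum $0.55$. The symplectic cuts
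\[
\mu_2+j\xi\geq e_1+\cdots+e_j,\qquad j=1,\ldots,\ell,
\]
are $\ell$ successive toric blow-ups inside $Q$, each at a point of the line $\{\xi=0\}$. Perform them in each $\Psi_i(Q)$ and call the result $(M,\omega)$. It contains $\itr X$. Its homology has a basis $H,E_{ij}$, for $i\leq3$ and $j\leq\ell$, with $\omega(H)=2$ and $\omega(E_{ij})=e_j$. In particular $c_1(M)\cdot[\omega]>0$. In the complement of $\itr X$ there are symplectic spheres, meeting $\omega$-orthogonally, in the classes
\[
S=H-\sum_{i,j}E_{ij},\qquad C_{ij}=E_{ij}-E_{i,j+1}\ \ (j<\ell),\qquad C_{i\ell}=E_{i\ell}.
\]
Let $\Sigma$ be their union.

Using discs in $\itr X$, we split $H_2(M,L)=H_2(M)\oplus H_1(L)$. For a class $A=(dH-\sum m_{ij}E_{ij},\gamma)$ we have $\omega(A)=2d-\sum e_jm_{ij}+a\phi(\gamma)$. Define the integer
\[
\nu(A)\coloneqq3d-\sum m_{ij}+\phi(\gamma),
\]
which equals $c_1(A)$ if $\gamma=0$. Expanding both sides shows that
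\begin{equation}\label{eq:nu}
a\,\nu(A)=\omega(A)+(a-\varepsilon)\,A\cdot S+\sum_{i,j}(e_j-\varepsilon)m_{ij}.
\end{equation}
We call $A$ \textbf{positive} if $\omega(A)>0$ and $A$ intersects every component of $\Sigma$ nonnegatively. The second condition says that $m_{i1}\geq\cdots\geq m_{i\ell}\geq0$ and $d\geq\sum m_{ij}$. By \eqref{eq:nu}, a positive class has $\nu\geq1$. Positive classes $A,B\in H_2(M)$ have degree $d\geq1$, and satisfy $A\cdot B\geq0$ and $N(A)>0$.

For an integer $m\geq1$, to be chosen later, let
\[
D\coloneqq m\Bigl(3\ell H-\sum_{i,j}E_{ij}\Bigr).
\]
Then $D^2>0$, $\omega(D)>0$, $D\cdot S=0$, and $D\cdot C_{ij}=0$ for $j<\ell$.

\begin{lemma}\label{lem:class}
Let $A=D-z_0S-\sum z_{ij}C_{ij}$ be positive, with integers $z_0,z_{ij}\geq0$. Then $N(A)\leq N(D)$, with equality only if $A=D$.
\end{lemma}
\begin{proof}
The degree of $A$ is $d=3\ell m-z_0$, and $\sum_jm_{ij}=\ell(m-z_0)+z_{i\ell}$. So $\sum_jm_{ij}\geq\ell m_*$, where $m_*=\max(m-z_0,0)$. By convexity,
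\[
N(A)=\frac{d(d+3)}2-\sum_{i,j}\frac{m_{ij}(m_{ij}+1)}2\leq\frac{d(d+3)}2-3\ell\,\frac{m_*(m_*+1)}2,
\]
with equality only if every $m_{ij}$ equals $m_*$. The right-hand side is $N(D)$ when $z_0=0$. It drops by $d+1-3\ell m_*\geq1$ each time $z_0$ increases by $1$.
\end{proof}

\subsection{Breaking curves of high genus}

Choose the Weinstein neighbourhood of Section \ref{sec:curves} inside $\itr X$, and choose $J^+$ so that $\Sigma$ is holomorphic. These choices do not depend on $m$. Then choose $N(D)$ points of $L$, and $J^-$ as in Lemma \ref{lem:generic}.

A \textbf{cap} of a building is a connected component of its top level. It may be nodal. Adding the limiting geodesics gives it a class in $H_2(M,L)$.

\begin{proposition}\label{prp:break}
There are embedded $J_t$-holomorphic curves $D^t$ of class $D$, with $t\to\infty$, which converge to a building with exactly $c_1(D)$ caps. Each cap has arithmetic genus $0$, at least one end, and a positive class with $\nu=1$. No two ends of caps are asymptotic to covers of the same orbit.
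\end{proposition}
\begin{proof}
Theorem \ref{thm:taubes} gives curves of class $D$ through the points. Their irreducible components outside $\Sigma$ have positive classes of bounded degree. Passing to a subsequence, we may assume that the classes $A_b$ of these components, their multiplicities $r_b$, their genera and the points on them are independent of $t$. We may also assume that each of them converges to a building.

\emph{Step 1: counting points on one component.} Consider a component of class $A$ and genus $g$ which contains $n$ of the points. Each cap of its limit has positive area and is a limit of parts of holomorphic curves not contained in $\Sigma$. So its class is positive. These classes add up to $A$, so there are at most $\nu(A)=c_1(A)$ caps.

Let $v$ run over the nonconstant irreducible components of the bottom level, where $v$ has genus $g_v$ and $s_v$ punctures. Cut the dual graph of the building at these $\sum_vs_v$ punctures. Each lower piece contains some $v$. Each upper piece contains a cap, which we reach by following positive punctures. A connected graph has at most one more vertex than it has edges, so
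\begin{equation}\label{eq:graph}
g-1\geq\sum_v(g_v+s_v-1)-\#\{\text{caps}\}.
\end{equation}
Neither the genus nor the number of punctures increases when $v$ is replaced by its underlying simple curve. Therefore
\begin{align*}
n&\leq\textstyle\sum_v(g_v+s_v-1)&&[\text{by Lemma \ref{lem:generic}}]\\
&\leq g-1+c_1(A)&&[\text{by \eqref{eq:graph} and the bound on the caps}]\\
&\leq N(A)&&[\text{by adjunction}].
\end{align*}

\emph{Step 2: all inequalities are equalities.} None of the points lies on $\Sigma$. So
\begin{align*}
N(D)&\leq\textstyle\sum_bN(A_b)&&[\text{by Step 1}]\\
&\leq N\bigl(\textstyle\sum_br_bA_b\bigr)&&[\text{since }N(A+B)=N(A)+N(B)+A\cdot B]\\
&\leq N(D)&&[\text{by Lemma \ref{lem:class}}].
\end{align*}
It follows that $r_b=1$, that $\sum_bA_b=D$, and that the $A_b$ are pairwise orthogonal. Since $A_b^2\geq0$, $D^2>0$ and $b^+(M)=1$, there is only one component $D^t$.

Equality also holds throughout Step 1. Hence $D^t$ is embedded and there are $c_1(D)$ caps, each with $\nu=1$. Each upper piece is a tree of genus $0$ components and contains exactly one cap. Each $v$ contains $g_v+s_v-1\geq1$ of the points, and no point lies on two of the $v$. So the simple curves underlying the $v$ are distinct and rigid, and each has as many punctures as the corresponding $v$. By Lemma \ref{lem:generic}, the punctures of the bottom level lie over pairwise distinct simple orbits.

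\emph{Step 3: the middle levels.} A nonconstant middle component has only one positive puncture. Otherwise, following two of them up to the cap would give a cycle in a tree. The classes in $H_1(L)$ of its negative ends add up to the class of its positive end. By Stokes' theorem, their total length is at most the length of the positive end. The triangle inequality forces equality, so the component covers an orbit cylinder.

By induction from the bottom level, it has only one negative puncture. Thus the ends of the caps have the same orbits as the punctures of the bottom level. Every cap has an end, because the building is connected and its bottom level is nonempty.
\end{proof}

For $i=1,2,3$, an \textbf{$i$-cap} is a cap of class $(\ell H-\sum_jE_{ij},\gamma)$ with $\phi(\gamma)=1-2\ell$. The size of the three discs enters the proof through the next lemma.

\begin{lemma}\label{lem:caps}
For each $i$ there are exactly $m$ $i$-caps, and the remaining caps have classes of the form $(0,\gamma)$. In every cap, all the ends belong to a single simple component, and their total length is at most $1/r$.
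\end{lemma}
\begin{proof}
The classes of the caps are positive and add up to $D$. So each such class $A$ satisfies $A\cdot S=0$ and $A\cdot C_{ij}=0$ for $j<\ell$. That is, $m_{ij}=m_i$ does not depend on $j$, and $d=\ell(m_1+m_2+m_3)$. Since $\nu(A)=1$, we get $\phi(\gamma)=1-2d$, and \eqref{eq:nu} becomes
\[
a=\omega(A)+(0.55-\ell\varepsilon)(m_1+m_2+m_3).
\]
As $a\leq1$ and $0.55-\ell\varepsilon>1/2$, we conclude that $m_1+m_2+m_3\leq1$ and $\omega(A)\leq1$. This proves the first assertion. By Stokes' theorem, the area of the cap in $\{|p|\leq r\}$ is at least $r$ times the total length of its ends. This gives the length bound.

The components of the cap which are not in $\Sigma$ have a positive total class $A'=A-z_0S-\sum z_{ij}C_{ij}$. Thus
\[
0<\omega(A')\leq2(d-z_0)+a(1-2d)=a+\varepsilon d-2z_0.
\]
Since $d\leq\ell$, this forces $z_0=0$. Then $\nu(A')=1-\sum_iz_{i\ell}\leq1$. Every simple curve outside $\Sigma$ has $\nu\geq1$, so there is only one nonconstant component outside $\Sigma$, and it is simple.
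\end{proof}

\subsection{Intersection numbers}

We now replace the caps by pairwise disjoint surfaces. Choose $\rho>0$ so small that the caps meet $\{|p|\leq\rho\}$ only in their ends, and that these ends are $C^1$-close to their pairwise disjoint orbit cylinders. The ends belong to simple curves, so we can also arrange that they are embedded near $|p|=\rho$.

For large $t$, the part of $D^t$ in $M\setminus\{|p|<\rho\}$ has one component for each cap. This component is embedded and has genus $0$, and near $|p|=\rho$ it is $C^1$-close to the cap. After a small isotopy we attach the ends of the cap to it. The resulting surfaces $P\subset M\setminus L$ are pairwise disjoint, and have the same classes and ends as the caps. From now on we refer to them as the caps.

Identify the $p$-plane with $H_1(L;\R)$ so that an end with boundary class $\gamma$ is asymptotic to a cylinder over the ray $\R_{>0}\gamma$. Two surfaces with such ends and no orbit in common have an intersection number in $M\setminus L$. The next formula is the analogue of the fan displacement rule of \cite{FS97}.

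\begin{lemma}\label{lem:fan}
Let $Z,Z'$ be integer combinations of such surfaces, with no orbit in common, whose classes $[Z],[Z']$ lie in the summand $H_2(M)$. Let $w\in H_1(L;\R)$ be parallel to none of the ends. Then
\[
[Z]\cdot[Z']=Z\cdot Z'+\sum nn'\,|\gamma\wedge\gamma'|.
\]
The sum runs over the ends $\gamma$ of $Z$ and $\gamma'$ of $Z'$, with coefficients $n$ and $n'$, such that $w\in\R_{>0}\gamma-\R_{>0}\gamma'$.
\end{lemma}
\begin{proof}
Straighten the ends near $L$, and close up $Z$ and $Z'$ by $2$-chains in $L$. Move the second cycle by $p\mapsto p+\sigma\beta(p)w$, where $\sigma>0$ is small and $\beta$ is a cutoff function equal to $1$ near $0$ and supported where the ends are straight. Each $2$-chain now misses the other cycle. Ends over the same ray remain disjoint, because their geodesics are disjoint.

So new intersections occur only where a ray $\R_{>0}\gamma$ crosses a ray $\sigma w+\R_{>0}\gamma'$. Over such a point the geodesics meet $|\gamma\wedge\gamma'|$ times. The signs are positive, since both sheets are complex for the standard complex structure on $T^2\times\R^2$.
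\end{proof}

Let $V$ be a constant vector field on $T^2$ which is parallel to none of the ends. For small $\sigma>0$, let $P^\sigma$ be a small perturbation of the cap $P$ which, on a neighbourhood of $\{|p|\leq\rho\}$, is its translate by $\sigma V$. Let $c_1(P)$ be half the Maslov index of the class of $P$.

\begin{lemma}\label{lem:self}
For every cap, $P\cdot P^\sigma\geq c_1(P)-\chi(P)$.
\end{lemma}
\begin{proof}
Let $P_0$ be the embedded part of $P$ outside $\{|p|<\rho\}$. Along $\partial P_0$, the tangent vector of $\partial P_0$ and $V$ form a complex frame of $TM$, which is homotopic to a constant frame of $T^2$. Hence the normal bundle of $P_0$ has Euler number $c_1(P)-\chi(P)$ relative to $V$. This is the contribution of $P_0$ to $P\cdot P^\sigma$.

In $\{0<|p|\leq\rho\}$ the structure $J^+$ is $T^2$-invariant, so both $P$ and $P^\sigma$ are holomorphic there. They have different asymptotic orbits, so the remaining intersections are finite in number and positive.
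\end{proof}

\begin{lemma}\label{lem:planes}
If $m$ is large enough, then for each $i$ there are two distinct $i$-caps $P_i,P_i'$ which are planes with the same boundary class $\gamma_i$.
\end{lemma}
\begin{proof}
The \textbf{type} of a cap consists of its class together with the unordered list of the classes of its ends. By Lemma \ref{lem:caps}, there is a constant $K$, independent of $m$, such that there are at most $K$ types and each has $c_1\leq K$.

Suppose that $P\neq P'$ have the same type. Apply Lemma \ref{lem:fan} to $Z=P-P'$ and $Z'=P^\sigma-P'^\sigma$. We have $[Z]=0$, and the sum over the ends cancels. Hence
\begin{align*}
0&=P\cdot P^\sigma+P'\cdot P'^\sigma&&[\text{since $P$ and $P'$ are disjoint}]\\
&\geq2\bigl(c_1(P)-\chi(P)\bigr)&&[\text{by Lemma \ref{lem:self}}].
\end{align*}
So $c_1(P)\leq\chi(P)\leq1$ for every cap whose type is repeated. At most $K$ caps have a type which is not repeated.

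There are $c_1(D)$ caps, so $\sum_P(c_1(P)-1)=0$. It follows that at most $K^2$ caps have $c_1\leq0$. If $m>K^2+K$, then for each $i$ some $i$-cap has $c_1\geq1$ and a repeated type. All caps of that type have $\chi=1$, so they are planes.
\end{proof}

\subsection{The bound on the Lagrangian capacity}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
By Lemma \ref{lem:cgh}, it remains to derive a contradiction from the six disjoint planes of Lemma \ref{lem:planes}. Choose coordinates $H_1(L)=\Z^2$ in which $\phi$ is the first coordinate. Then $\gamma_i=(1-2\ell,y_i)$, and we may assume that $y_1\leq y_2\leq y_3$.

Let $n_1,n_2,n_3$ be integers with $\sum_in_i=\sum_in_iy_i=0$, and put $Z=\sum_in_iP_i$ and $Z'=\sum_in_iP_i'$. Both have the class $-\sum_{i,j}n_iE_{ij}\in H_2(M)$, and $Z\cdot Z'=0$. So Lemma \ref{lem:fan} reads
\begin{equation}\label{eq:final}
-\ell\sum_in_i^2=(2\ell-1)\sum n_in_j|y_i-y_j|,
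\end{equation}
where the last sum is over the pairs $(i,j)$ with $w\in\R_{>0}\gamma_i-\R_{>0}\gamma_j$.

If two of the $y_i$ are equal, give them the coefficients $1$ and $-1$, and give the third the coefficient $0$. Then \eqref{eq:final} says that $-2\ell=0$, which is false. So $b=y_2-y_1$ and $c=y_3-y_2$ are positive integers. Take $(n_1,n_2,n_3)=(c,-b-c,b)$ and $w=\gamma_1+\gamma_2$. Only the pair $(2,3)$ contributes, and \eqref{eq:final} becomes $2\ell(b^2+bc+c^2)=(2\ell-1)\,bc\,(b+c)$. Equivalently,
\[
\frac1b+\frac1c-\frac1{b+c}=1-\frac1{2\ell}.
\]
The left-hand side exceeds $1$ if $b=1$ or $c=1$, and it is at most $3/4$ if $b,c\geq2$. The right-hand side lies strictly between $3/4$ and $1$. This contradiction shows that $c_L(X)\leq1-1/80\ell$.
\end{proof}

\end{document}
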